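\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\calclayout

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\mA}{{\mathbb A}}
\newcommand{\mC}{{\mathbb C}}
\newcommand{\mP}{{\mathbb P}}

\title[Reduced degenerations in flag varieties]
{On reduced degenerations of subvarieties and orbit closures in flag
varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a normal variety that is finite over a complex flag
variety, for example the normalization of an arbitrary subvariety. We
construct a flat degeneration of $Y$ to a reduced union of copies of
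Schubert varieties, with one copy for each unit of multiplicity in the
class of $Y$, and we determine its seminormalization. The limit is
seminormal if and only if the curves cut on $Y$ by general translates
of Schubert varieties are rational; equivalently, the Hilbert function
of $Y$ attains an explicit upper bound. Every reduced limit of such
varieties is Cohen-Macaulay and Du Bois. These results apply to the
normalizations of all orbit closures of spherical subgroups, whatever
their multiplicities.
\end{abstract}

\maketitle

\section*{Introduction}

A subvariety $V$ of a flag variety $X=G/P$ is homologous to a
combination $\sum c_u[X_u]$ of Schubert varieties, with non-negative
coefficients. If all $c_u$ are $0$ or $1$, then $V$ is normal with
rational singularities, and it degenerates to a reduced Cohen-Macaulay
union of Schubert varieties. Brion obtained these results for orbit
closures of spherical subgroups in \cite{B1}, and then for all
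multiplicity-free subvarieties in \cite{B3}. See \cite{Kn} for a
related normality criterion, and \cite{La} for $F$-rationality in
positive characteristics.

\smallskip

Higher multiplicities occur already among orbit closures, where the
non-zero $c_u$ are powers of $2$, see \cite{B1}. Then the limit
subscheme supported on the Schubert varieties is non-reduced, and $V$
may fail to be normal \cite{BE}. It is asked in \cite{B1} whether the
normalization of an orbit closure has rational singularities. Recent
results on the singularities of a family of orbit closures in
symmetric varieties can be found in \cite{BS}.

\smallskip

In this paper, we remove the assumption on the multiplicities. We
replace $V$ by its normalization or, more generally, by any normal
variety $Y$ with a finite morphism $f:Y\to X$. The preimages in $Y$ of
general translates of the opposite Schubert varieties $X^w$ will be
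called its Schubert sections. Let $n_w$ be the number of components of
the section defined by $X^w$. All these components form a poset $\Pi$
lying over the Bruhat order. In Section 1, we glue copies of Schubert
varieties along $\Pi$ into a seminormal scheme $X_\Pi$, finite over
$X$.

\smallskip

In Section 2, we show that {\sl every $Y$ degenerates flatly to a
reduced scheme $Y_0$ with seminormalization $X_\Pi$} (Theorem
\ref{degeneration}). Thus, a Schubert variety of multiplicity $c_u$
separates into $c_u$ sheets, each of them isomorphic to $X_u$. It
follows that
$$
h^0(Y,L)\leq\sum_w n_w\,h^0(X_w,L(-\partial X_w))
$$
for any globally generated line bundle $L$ on $X$, where
$\partial X_w$ denotes the complement of the open cell in $X_w$.

\smallskip

Our main results are in Section 3. We say that $Y$ has sectional genus
zero if its one-dimensional Schubert sections consist of rational
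curves. We prove that {\sl every reduced limit of varieties of
sectional genus zero is Cohen-Macaulay and Du Bois} (Theorem
\ref{limits}). This property characterizes them: {\sl the sectional
genus of $Y$ is zero if and only if $Y_0=X_\Pi$, if and only if the
above bound is attained for one ample $L$} (Theorem \ref{main}). Such
a variety has rational singularities, and it is projectively normal
for every ample $L$. For multiplicity-free subvarieties, this gives
back the theorem of \cite{B3} over the complex numbers. For projective
space, it gives back the characterization of varieties of minimal
degree by their sectional genus, see \cite{F}.

\smallskip

In Section 4, we show that the normalization of any orbit closure of a
connected spherical subgroup $H$ has sectional genus zero (Theorem
\ref{spherical}). So it degenerates to the reduced Cohen-Macaulay
scheme $X_\Pi$, and all non-zero $n_w$ are powers of $2$. This extends
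the degeneration theorem of \cite{B1} to all orbit closures. It also
answers the above question for the Borel orbit closures in $G/H$.

\smallskip

Several of our tools come from earlier work. Alexeev and Knutson
\cite{AK} obtain reduced limits by normalizing the total space after a
base change; no base change is needed in Theorem \ref{degeneration}.
The poset $\Pi$ is an analogue of their rooted forest, and also of the
poset of a Seshadri stratification \cite{CFL}. We pass from Schubert
sections to line bundles by means of a filtration due to Mathieu
\cite{M} and to Littelmann and Seshadri \cite{LS}. The argument of
Section 4 is an elementary form of the convolution arguments of
\cite{LV} and \cite{MS}.

\smallskip

We do not treat the embeddings of $G/H$, nor positive characteristics
(Section 3 uses Hodge theory and semistable reduction). Nor do we
decide which orbit closures are themselves normal.

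\medskip

\noindent
{\sl Notation.} The ground field is $\mC$, and varieties are
irreducible. Let $G$ be a connected reductive group, with opposite
Borel subgroups $B$, $B^-$ and maximal torus $T=B\cap B^-$. Let
$P\supseteq B$ be a parabolic subgroup and let $X=G/P$. The $T$-fixed
points $e_w$ of $X$ are indexed by the set $W^P$ of minimal coset
representatives in the Weyl group, with length function $\ell$ and
Bruhat order $\leq$. The cells $C_w=Be_w$ and $C^w=B^-e_w$ have
closures $X_w$ and $X^w$, of dimension and codimension $\ell(w)$
respectively. Let $\cI_w$ be the ideal sheaf of
$\partial X_w=X_w-C_w$ in $X_w$. For a line bundle $L$ on $X$, put
$$
h_w(L)=\dim H^0(X_w,\cI_w\otimes L).
$$
We write $L$ for its pull-back under any morphism to $X$.

\section{Schubert sections and their poset}

We begin by stating the known results on Schubert varieties that we
shall use.

\smallskip

\noindent
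(A) Schubert varieties have rational singularities, and the
scheme-theoretic intersection of two unions of them is reduced. If $Z$
is such a union and $L$ is globally generated, then
$H^0(X,L)\to H^0(Z,L)$ is surjective and $H^i(Z,L)=0$ for $i\geq 1$.
If $L$ is ample, then the ring $\bigoplus_k H^0(X,L^k)$ and the ideal
of $Z$ in it are generated in degree $1$. See \cite{R} and \cite{BL};
the last assertion follows from the standard monomial basis of
\cite{BL}.

\smallskip

\noindent
(B) For $w\leq u$, the intersection $X_u\cap X^w$ is irreducible of
dimension $\ell(u)-\ell(w)$; the cells $C_u$ and $C^w$ meet
transversally along a dense subset of it. The classes $[\cO_{X^w}]$
and $[\cI_w]$ form dual bases of the Grothendieck group $K(X)$, for the
pairing $\chi(a\cdot b)$. See \cite{BL} \S 1 and \S 3.

\smallskip

\noindent
(C) If $L$ is globally generated, then $L\vert_{X^w}$ has a finite
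filtration by coherent subsheaves, with successive quotients of the
form $\cO_{X^v}$, $v\geq w$. See \cite{M} and \cite{LS} for $P=B$. The
general case follows by pulling back to $G/B$: by (B), all quotients
of the filtration are then pulled back from $X$, so that the
filtration descends.

\smallskip

We also need a standard variant of Kleiman's transversality theorem
\cite{Kl}; compare \cite{B2}.

\begin{lemma}\label{general}
Let $\varphi:Z\to X$ be a morphism from a variety. Replace $\varphi$
by $g\varphi$ for a general $g\in G$, and let $Z_w$ be the scheme
$\varphi^{-1}(X^w)$. Then:

\noindent
(i) ${\rm Tor}_i^{\cO_X}(\cO_Z,\cO_{X^w})=0$ for $i\geq 1$.

\noindent
(ii) $Z_w$ is empty or of pure codimension $\ell(w)$ in $Z$, and
$\varphi^{-1}(C^w)$ is dense in it. No component of $Z_w$ lies in a
proper closed subset of $Z$ given in advance.

\noindent
(iii) If $Z$ is normal (resp.\ has rational singularities), then the
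same holds for $Z_w$.
\end{lemma}

\begin{proof}
The map $m:G\times Z\to X$, $(g,z)\mapsto g\varphi(z)$ is
$G$-equivariant, and hence a locally trivial fibration for the Zariski
topology. So $m$ is flat, and $m^{-1}(X^w)$ is a variety of
codimension $\ell(w)$. By (A), this variety is normal (resp.\ has
rational singularities) if $Z$ is. Now $Z_w$ is a general fiber of the
projection $m^{-1}(X^w)\to G$. Generic flatness yields (i) and the
codimension of $Z_w$; both properties in (iii) pass to general fibers
in characteristic zero. The rest of (ii) follows from the codimension
statement, applied to the $X^v$ with $v>w$ and to the components of
the given closed subset.
\end{proof}

In the sequel, $Y$ denotes a normal variety of dimension $d$ and
$f:Y\to X$ a finite morphism. We write
$f_*[Y]=\sum_{\ell(u)=d}c_u[X_u]$, and we replace $f$ by a general
translate.

\medskip

\noindent
{\sl Definition.} The {\sl Schubert sections} of $Y$ are the normal
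schemes $Y_w=f^{-1}(X^w)$. Let $S_w$ be the set of components of $Y_w$,
let $n_w$ be its cardinality, and let $\Pi$ be the disjoint union of
the $S_w$. For $\sigma\in S_w$, we write $Y_\sigma$ for that component
and we put $w(\sigma)=w$. We order $\Pi$ by setting $\sigma\leq\tau$ if
$w(\sigma)\leq w(\tau)$ and $Y_\tau\subseteq Y_\sigma$.

\medskip

The components of $Y_w$ are disjoint. Thus, for $\tau\in S_v$ and
$w\leq v$, there is a unique $\sigma\in S_w$ such that
$\sigma\leq\tau$. This defines a map $S_v\to S_w$.

\begin{lemma}\label{divide}
We have $n_u=c_u$ if $\ell(u)=d$. In general, $n_w\neq 0$ if and only
if $c_u\neq 0$ for some $u\geq w$, and then $n_w$ divides all these
$c_u$.
\end{lemma}

\begin{proof}
If $\ell(u)=d$, then $Y_u$ consists of $c_u$ reduced points. If $Y_w$
has positive dimension, then $f(Y_w)$ is not contained in the affine
space $C^w$, so that $Y_v$ is non-empty for some $v>w$. This implies
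the criterion for $n_w\neq 0$.

Let $w\leq u$ and $c_u\neq 0$. With the notation of the preceding
proof, consider the Stein factorization of $m^{-1}(X^w)\to G$. Over a
dense open subset of $G$, it is an \'etale cover with fiber $S_w$; it
is connected because $m^{-1}(X^w)$ is irreducible. The same holds for
$u$, and $S_u\to S_w$ is induced by a morphism of these covers. So all
its fibers have the same cardinality.
\end{proof}

The same argument shows that $\Pi$ does not depend on the general
translate, up to isomorphism. We now glue Schubert varieties along
$\Pi$. Define a coherent sheaf of $\cO_X$-algebras by
$$
\cA=\Big\{(a_\sigma)\in\prod_{\sigma\in\Pi}\cO_{X_{w(\sigma)}}
~\Big\vert~ a_\tau\vert_{X_{w(\sigma)}}=a_\sigma
\text{ whenever }\sigma\leq\tau\Big\},
$$
and let $X_\Pi={\rm Spec}_X\,\cA$. This is a reduced scheme, finite
over $X$. It is the union of closed subvarieties $X_\sigma$ that are
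mapped isomorphically to $X_{w(\sigma)}$; it is also the union of their
open cells.

Recall that a reduced scheme of finite type over $\mC$ is
{\sl seminormal} if every finite bijective morphism to it from a
reduced scheme is an isomorphism.

\begin{lemma}\label{glue}
(i) $X_\Pi$ is seminormal.

\noindent
(ii) $\cA$ has a filtration with successive quotients
$\cI_{w(\sigma)}$, $\sigma\in\Pi$.

\noindent
(iii) If $L$ is globally generated, then
$h^0(X_\Pi,L)=\sum_w n_wh_w(L)$, and $H^i(X_\Pi,L)=0$ for $i\geq 1$.

\noindent
(iv) If $L$ is ample, then the product map
$H^0(X_\Pi,L)\otimes H^0(X,L^k)\to H^0(X_\Pi,L^{k+1})$ is surjective
for all $k\geq 0$. In particular, the $\cO_X$-module $\cA\otimes L$ is
globally generated.
\end{lemma}

\begin{proof}
(i) Let $X'\to X_\Pi$ be finite and bijective, with $X'$ reduced. Each
$X_\sigma$ is normal, and hence isomorphic to its reduced preimage in
$X'$. Restricting functions to these preimages embeds $\cO_{X'}$ into
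$\cA$, compatibly with the inclusion $\cA\subseteq\cO_{X'}$. Thus,
$X'=X_\Pi$.

(ii) Define $\cA_J$ like $\cA$, for any lower subset $J$ of $\Pi$. Let
$\tau$ be maximal in $J$ and let $v=w(\tau)$. The projection
$\cA_J\to\cA_{J-\{\tau\}}$ has kernel $\cI_v$. It is surjective: the
elements below $\tau$ correspond bijectively to the $w<v$, and a
compatible family of functions on these $X_w$ glues to a function on
$\partial X_v$, since intersections are reduced by (A). That function
extends locally to $X_v$. We conclude by induction on $J$.

(iii) and (iv) hold for each $\cI_w$ in place of $\cA$, with $h^0$
equal to $h_w(L)$, as follows from (A) applied to $X_w$ and
$\partial X_w$. So they follow from (ii).
\end{proof}

\section{A reduced degeneration}

Choose a one-parameter subgroup $\theta:\mC^*\to T$ that is negative on
all roots of $B$, and consider the finite morphism
$$
Y\times\mC^*\to X\times\mC^*,\quad (y,t)\mapsto(\theta(t)f(y),t).
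$$
Let $\cY$ be the normalization, in the function field of
$Y\times\mC^*$, of the closure of its image in $X\times\mA^1$. We
obtain a finite morphism
$$
F:\cY\to X\times\mA^1.
$$
The family $\cY\to\mA^1$ is flat and projective, and it restricts to
$Y\times\mC^*$ over $\mC^*$. Let $Y_0$ be its scheme-theoretic fiber at
$0$. We still denote by $F$ the morphism $Y_0\to X$.

\begin{theorem}\label{degeneration}
(i) The scheme $Y_0$ is reduced. Each of its irreducible components is
mapped isomorphically onto a Schubert variety $X_u$, and exactly $c_u$
components lie over $X_u$.

\noindent
(ii) There is a finite bijective morphism $X_\Pi\to Y_0$ over $X$.
Thus, $X_\Pi$ is the seminormalization of $Y_0$.
\end{theorem}

\begin{proof}
We shall use Grothendieck's connectedness theorem (\cite{G} XIII 2.1)
in the following form. Let $Z$ be defined by $r$ equations near a point
$z$ of a normal variety of dimension $m$. Then any two irreducible
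components of $Z$ through $z$ are joined by a chain of such components,
in which consecutive terms meet in dimension at least $m-r-1$ at $z$.

Recall also the local structure of $X$ at $e_w$. There is a unipotent
subgroup $U_w$ of $B$, normalized by $T$, such that
$(a,x)\mapsto ax$ is an isomorphism from $U_w\times C^w$ onto a
$T$-stable affine open subset $\Omega_w$ of $X$; moreover,
$U_we_w=C_w$. Let $p:\Omega_w\to U_w$ be the first projection. For
$a\in U_w$, put $a_t=\theta(t)^{-1}a\theta(t)$. By our choice of
$\theta$, the maps $(a,t)\mapsto a_t$ and $(x,t)\mapsto\theta(t)x$
extend to morphisms $U_w\times\mA^1\to U_w$ and
$C^w\times\mA^1\to C^w$, with values $1$ and $e_w$ at $t=0$.

\smallskip

\noindent
{\sl Step 1: the image of $Y_0$.} Let $z\in Y_0$ lie over $ae_w\in C_w$.
In the classical topology, $z$ is the limit of a sequence
$(y_k,t_k)$ in $Y\times\mC^*$; we may assume that $y_k$ tends to some
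$y\in Y$. For large $k$, write $\theta(t_k)f(y_k)=a(k)x(k)$ with
$a(k)\in U_w$ and $x(k)\in C^w$. Then $a(k)$ tends to $a$, and
\begin{equation}\label{seq}
f(y_k)\in a(k)_{t_k}\,C^w.
\end{equation}
As $a(k)_{t_k}$ tends to $1$, we obtain $f(y)\in X^w$. So $Y_w$ is
non-empty, and $\ell(w)\leq d$. Since $Y_0$ has pure dimension $d$,
each of its components is mapped onto some $X_u$ with $\ell(u)=d$.

\smallskip

\noindent
{\sl Step 2: the cells of dimension $d$.} Let $\ell(w)=d$. Then $Y_w$
consists of $c_w$ smooth points $q_i$ of $Y$, lying over $C^w$, at which
$p\circ f$ is \'etale. Choose disjoint classical neighborhoods $N_i$ of
the $q_i$ that are mapped biholomorphically onto the same neighborhood
$N$ of $1$ in $U_w$; let $s_i:N\to N_i$ be the inverse maps. Then
$f(s_i(a))=a\,b_i(a)$ with $b_i:N\to C^w$ holomorphic.

The set $M=\{(a,t)~\vert~a_t\in N\}$ is an open neighborhood of
$U_w\times\{0\}$ in $U_w\times\mA^1$. For $(a,t)\in M$ with $t\neq 0$,
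put $j_i(a,t)=(s_i(a_t),t)\in\cY$. Then
$$
F(j_i(a,t))=(a\,\theta(t)b_i(a_t),\,t).
$$
The right-hand side extends holomorphically to $M$, with value
$(ae_w,0)$ at $t=0$. As $F$ is finite, the regular functions on
$F^{-1}(\Omega_w\times\mA^1)$ pull back under $j_i$ to functions that
are locally bounded on $M$. So $j_i$ extends to a holomorphic map
$M\to\cY$. This map is a section of $(p\times{\rm id})\circ F$; since
$\cY$ is normal of the same dimension as $M$, it is an open embedding.

The open sets $j_i(M)$ are disjoint over $t\neq 0$, and hence disjoint.
They contain all points $z$ of $Y_0$ over $C_w$. Indeed, the point $y$
of Step 1 is one of the $q_i$; by (\ref{seq}) we then have
$(y_k,t_k)=j_i(a(k),t_k)$ for large $k$, so that $z=j_i(a,0)$.

Thus, the part of $Y_0$ over $C_w$ is a disjoint union of $c_w$ reduced
copies of $C_w$, along which $\cY$ is smooth. By Step 1, $Y_0$ is
generically reduced. It has no embedded points, being a Cartier divisor
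in a normal variety; so it is reduced. Each component is finite and
birational over a normal variety $X_u$, and hence isomorphic to it.
This proves (i). We call these components the {\sl sheets}. Distinct
sheets meet only over cells of dimension less than $d$.

\smallskip

\noindent
{\sl Step 3: the smaller cells.} A sheet over $X_u$ contains one copy
of each $X_w$ with $w\leq u$. Let $z\in Y_0$ lie over $C_w$. We claim
that all sheets through $z$ contain the same copy of $X_w$.

By the connectedness theorem, it suffices to consider two distinct
sheets whose intersection has an irreducible component $D$ of dimension
$d-1$ through $z$. By Step 2, $F(D)$ lies in the union of the cells of
dimension at most $d-1$. So it is a Schubert variety $X_v$. Since $X_v$
meets $C_w$, it contains $X_w$. Both copies of $X_w$ are therefore
contained in $D$, and they coincide. The claim is proved.

Let $\Sigma_w$ be the finite set of points of $Y_0$ over $e_w$. By the
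claim, each point of $\Sigma_w$ lies on a unique copy of $X_w$, and
$Y_0$ is the disjoint union of the open cells of all these copies, as
$w$ varies.

\smallskip

\noindent
{\sl Step 4: a bijection from $S_w$ to $\Sigma_w$.} The scheme
$\cY^w=F^{-1}(C^w\times\mA^1)$ is defined by $\ell(w)$ equations in an
open subset of $\cY$. So its components have dimension at least
$d+1-\ell(w)$. On the other hand, $\cY^w\cap Y_0$ is the union of its
traces on the sheets. The non-empty traces are isomorphic to varieties
$X_u\cap C^w$, irreducible of dimension $d-\ell(w)$ by (B). It follows
that the components of $\cY^w$ are the closures $\cY_\sigma$ in $\cY^w$
of the sets
$$
(Y_\sigma\cap f^{-1}(C^w))\times\mC^*,\qquad\sigma\in S_w.
$$

The action $s\cdot(y,t)=(y,st)$ of $\mC^*$ extends to $\cY$, and it
covers the action $s\cdot(x,t)=(\theta(s)x,st)$ on $X\times\mA^1$. The
latter contracts $C^w\times\mA^1$ to $(e_w,0)$. Thus, the coordinate
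ring of $\cY_\sigma$ is a graded domain, finite over a positively graded
polynomial ring. So it has no negative degrees, and its part of degree
$0$ is $\mC$. In other words, $\cY_\sigma$ has a unique fixed point
$z_\sigma$; this is its only point in $\Sigma_w$.

The map $\sigma\mapsto z_\sigma$ is surjective onto $\Sigma_w$. Suppose
that it is not injective. By the connectedness theorem, two distinct
$\cY_\sigma$ meet in dimension at least $d-\ell(w)$. They are disjoint
over $t\neq 0$; so both contain the trace of $\cY^w$ on some sheet, say
over $X_u$. In particular, both contain a point $z$ over $C_u\cap C^w$.
Near $z$, the variety $\cY$ is smooth and $Y_0$ identifies with $C_u$,
by Step 2. As $C_u$ is transversal to $C^w$, the $\ell(w)$ equations of
$\cY^w$ have independent differentials at $z$. So $\cY^w$ is smooth at
$z$, a contradiction.

\smallskip

\noindent
{\sl Step 5: the order.} Let $X'_\sigma\subseteq Y_0$ be the copy of
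$X_{w(\sigma)}$ through $z_\sigma$. We check that
$X'_\sigma\subseteq X'_\tau$ if $\sigma\leq\tau$. Put $w=w(\sigma)$. The
closure $\overline{\cY}_\sigma$ of $Y_\sigma\times\mC^*$ in $\cY$
contains $\cY_\tau$, and hence $z_\tau$. Its intersection with $Y_0$ has
pure dimension $d-\ell(w)$ and lies over $X^w$. By (B), this
intersection is a union of sets $E\cap F^{-1}(X^w)$, where $E$ is a
sheet. Choose one such $E$ through $z_\tau$. The point of $E$ over $e_w$
lies in $\overline{\cY}_\sigma\cap\cY^w=\cY_\sigma$, so that it equals
$z_\sigma$. By Step 3, $E$ contains both $X'_\sigma$ and $X'_\tau$; this
gives the inclusion.

Now restriction to the $X'_\sigma$ embeds $F_*\cO_{Y_0}$ into $\cA$. The
resulting finite morphism $X_\Pi\to Y_0$ maps $X_\sigma$ isomorphically
to $X'_\sigma$. It is bijective, since the open cells of the $X_\sigma$
cover $X_\Pi$ and those of the $X'_\sigma$ form a partition of $Y_0$.
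With Lemma \ref{glue} (i), this proves (ii).
\end{proof}

\begin{corollary}\label{bound}
For any globally generated line bundle $L$ on $X$, we have
\begin{equation}\label{ineq}
h^0(Y,L)\leq\sum_{w\in W^P}n_w\,h_w(L).
\end{equation}
\end{corollary}

\begin{proof}
We have $h^0(Y,L)\leq h^0(Y_0,L)\leq h^0(X_\Pi,L)$, by semicontinuity
and the inclusion $F_*\cO_{Y_0}\subseteq\cA$. Apply Lemma \ref{glue}
(iii).
\end{proof}

By Lemma \ref{divide}, we may replace $n_w$ in (\ref{ineq}) by the
greatest common divisor of the $c_u$, $u\geq w$. This bounds the Hilbert
function of any subvariety of $X$ in terms of its class.

\medskip

\noindent
{\sl Example 1.} Let $X=\mP^n$ and let $Y$ have dimension $d\geq 1$ and
degree $\delta$. Its general linear sections of positive dimension are
irreducible. So $X_\Pi$ consists of $\delta$ copies of $\mP^d$, glued
along a common hyperplane. For $L=\cO(1)$, the inequality (\ref{ineq})
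reads $h^0(Y,L)\leq d+\delta$; this is the non-negativity of Fujita's
$\Delta$-genus \cite{F}. If $Y$ is a smooth plane cubic, then $Y_0$
consists of three lines through a point and has arithmetic genus $1$;
it is not seminormal.

\section{Varieties of sectional genus zero}

\noindent
{\sl Definition.} The variety $Y$, with its finite morphism to $X$, has
{\sl sectional genus zero} if each Schubert section $Y_w$ of dimension
$1$ is a disjoint union of projective lines.

\medskip

We first show that this condition on curves controls the sections of
all dimensions.

\begin{proposition}\label{acyclic}
Let $Y$ have sectional genus zero, let $Z\to Y$ be a projective
resolution of singularities, and let $\varphi:Z\to X$ be a general
translate of the composite map. Then $H^i(Z_w,\cO_{Z_w})=0$ for all
$w\in W^P$ and $i\geq 1$.
\end{proposition}

\begin{proof}
By Lemma \ref{general}, $Z_w$ has rational singularities and is
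birational to $Y_w$. We argue by induction on its dimension $e$. If
$e\leq 1$, then $Z_w\cong Y_w$ and there is nothing to prove. So let
$e\geq 2$; the assertion holds for all $Z_v$ with $v>w$. Choose an ample
line bundle $L$ on $X$.

Consider first the case where $0<i<e$. There is a section of $L$ on
$X^w$ with zero set $X^w-C^w$, namely an extremal weight vector. Choose
a projective resolution $Z'\to Z_w$ on which this section has a divisor
$\sum m_jD_j$ with smooth components $D_j$. Any class in
$$
H^i(Z_w,\cO_{Z_w})=H^i(Z',\cO_{Z'})
$$
is represented by the conjugate of a holomorphic $i$-form $\eta$ on
$Z'$. Each $D_j$ is mapped into some $Z_v$ with $v>w$. By induction, the
class restricts to zero on $D_j$; hence so does $\eta$, by Hodge theory.
Let $\omega$ be the pull-back to $Z'$ of a K\"ahler form of class
$c_1(L)$. Then
$$
\int_{Z'}\eta\wedge\overline\eta\wedge\omega^{e-i}=
\sum_j m_j\int_{D_j}\eta\wedge\overline\eta\wedge\omega^{e-i-1}=0.
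$$
The form $\omega$ is semipositive, and it is positive on a dense open
subset since $Z'$ is generically finite over its image in $X$. So, up to
a non-zero constant factor, the first integrand is non-negative, and it
is positive wherever $\omega>0$ and $\eta\neq 0$. Thus, $\eta=0$.

Next consider $i=e$. In a filtration of $L^k\vert_{X^w}$ as in (C),
exactly one quotient has support $X^w$. It is the first term of the
filtration, because $L^k\vert_{X^w}$ has no torsion. So we have an exact
sequence
$$
0\to\cO_{X^w}\to L^k\vert_{X^w}\to\cQ\to 0
$$
where $\cQ$ is filtered by sheaves $\cO_{X^v}$ with $v>w$. By Lemma
\ref{general} (i), this sequence and this filtration are preserved by
$\varphi^*$. As $e\geq 2$, induction yields
$H^{e-1}(Z,\varphi^*\cQ)=0$. Hence $H^e(Z_w,\cO_{Z_w})$ embeds into
$H^e(Z_w,L^k)$. For large $k$, the latter equals
$H^0(X,R^e\varphi_*\cO_{Z_w}\otimes L^k)$. This vanishes, since all
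fibers of $Z_w\to X$ have dimension less than $e$.
\end{proof}

\begin{lemma}\label{bundles}
Let $\varphi:Z\to X$ be a morphism from a variety, not necessarily
complete, satisfying Lemma \ref{general} (i). If
$H^i(Z_w,\cO_{Z_w})=0$ for all $w$ and all $i\geq 1$, then $H^i(Z,L)=0$
for all globally generated line bundles $L$ on $X$ and all $i\geq 1$.
\end{lemma}

\begin{proof}
By (C) and the vanishing of Tor, the sheaf $\varphi^*L$ has a filtration
with quotients of the form $\cO_{Z_w}$.
\end{proof}

Applying this to large powers of an ample line bundle, we obtain the
vanishing of the higher direct images of $\cO_Z$ on $Y$, in the setting
of Proposition \ref{acyclic}. Hence:

\begin{corollary}\label{rational}
If $Y$ has sectional genus zero, then its singularities are rational,
and $H^i(Y,L)=0$ for all globally generated $L$ on $X$ and all
$i\geq 1$.
\end{corollary}

We now turn to families.

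\begin{theorem}\label{limits}
Let $C$ be a smooth curve with a point $0$, and let $\cV\to X\times C$
be a finite morphism such that $\cV$ is flat over $C$. Assume that the
fibers $V_c$, $c\neq 0$, are normal varieties of sectional genus zero,
and that $V_0$ is reduced. Then:

\noindent
(i) $V_0$ is Cohen-Macaulay and Du Bois; in particular, it is
seminormal.

\noindent
(ii) $H^i(V_0,L)=0$ for all globally generated $L$ on $X$ and all
$i\geq 1$.

\noindent
(iii) The normalization of each irreducible component of $V_0$ has
sectional genus zero.
\end{theorem}

\begin{proof}
The scheme $\cV$ is a normal variety, by Serre's criterion. Neither the
assumptions nor the fiber $V_0$ are affected by a finite base change, or
by shrinking $C$ around $0$. So, by semistable reduction \cite{KKMS}, we
may assume that $C$ is affine and that there is a projective resolution
$\pi:\cZ\to\cV$ with the following properties: the fiber $Z_0$ is a
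reduced divisor with simple normal crossings, and $Z_c\to V_c$ is a
resolution for all $c\neq 0$.

Let $\varphi:\cZ\to X$ be the composite map. Consider the pairs
$(g,c)\in G\times C$ such that the structure sheaves of all schemes
$Z_c\cap(g\varphi)^{-1}(X^w)$ have no higher cohomology. They form a
constructible set. By Proposition \ref{acyclic}, it meets
$G\times\{c\}$ along a dense subset for each $c\neq 0$. So it contains a
dense open subset of $G\times C$. Replace $\varphi$ by $g\varphi$ for a
general $g$. Then this vanishing holds for general $c$, and Lemma
\ref{general} applies to $\cZ$ and to the components of $Z_0$. In
particular, each $\cZ_w$ has rational singularities, and none of its
components lies in $Z_0$. After shrinking $C$, all these components
dominate $C$.

By a theorem of Koll\'ar (\cite{Ko} Theorem 2.1), the higher direct
images of the canonical sheaf under a surjective projective morphism
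from a smooth variety are torsion-free. Over a smooth curve they are
locally free; by duality, so are the higher direct images of the
structure sheaf. Applying this to a resolution of $\cZ_w$, we see that
the sheaves $R^iq_*\cO_{\cZ_w}$ are locally free, where $q:\cZ_w\to C$
denotes the projection. For $i\geq 1$ they vanish generically, and hence
everywhere. As $C$ is affine, this means that
\begin{equation}\label{total}
H^i(\cZ_w,\cO_{\cZ_w})=0\quad\text{for all }w\in W^P\text{ and }i\geq 1.
\end{equation}

By Lemma \ref{bundles}, $H^i(\cZ,L)=0$ for $i\geq 1$ and all globally
generated $L$. Taking for $L$ large powers of an ample line bundle, we
obtain $R\pi_*\cO_\cZ=\cO_\cV$. So $\cV$ has rational singularities, and
$V_0$ is Cohen-Macaulay. Moreover, $H^i(\cV,L)=0$ for $i\geq 1$. We may
assume that $0$ has an equation $t$ on $C$; then the exact sequence
defined by multiplication by $t$ yields (ii). It also shows that
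$$
R\pi_*\cO_{Z_0}=\cO_{V_0}.
$$
Now $Z_0$ is Du Bois, as a reduced normal crossings divisor. By
Kov\'acs's criterion \cite{Kv}, the target of a proper morphism from a
Du Bois scheme is Du Bois whenever the map from its structure sheaf to
the derived direct image has a left inverse. This proves (i).

Finally, let $d=\dim V_0$ and $\ell(w)=d-1$. Then $Z_0\cap\cZ_w$ is
empty or a curve. By (\ref{total}), its structure sheaf has no $H^1$; so
its components are rational. Since $\cV$ is normal, each component of
$V_0$ is birational to a component of $Z_0$. Together with Lemma
\ref{general} (ii), this implies (iii).
\end{proof}

By \cite{AK}, any family as above over a punctured curve acquires a
unique reduced limit, finite over $X$, after a finite base change. So
Theorem \ref{limits} applies to all limits of varieties of sectional
genus zero in the complete moduli space of branchvarieties of $X$.

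We come to our main characterization; $Y_0$ denotes again the limit of
Theorem \ref{degeneration}.

\begin{theorem}\label{main}
For a normal variety $Y$ with a finite morphism to $X$, the following
conditions are equivalent:

\noindent
(i) $Y$ has sectional genus zero.

\noindent
(ii) Every reduced limit of $G$-translates of $Y$, in a flat family
finite over $X\times C$, is Cohen-Macaulay and Du Bois.

\noindent
(iii) $Y_0$ is seminormal, that is, $Y_0=X_\Pi$.

\noindent
(iv) Equality holds in (\ref{ineq}) for all globally generated $L$.

\noindent
(v) Equality holds in (\ref{ineq}) for one ample $L$.

Under these conditions, $X_\Pi$ is Cohen-Macaulay. Moreover, any ample
$L$ on $X$ is very ample on $Y$, and the ring
$\bigoplus_{k\geq 0}H^0(Y,L^k)$ is Cohen-Macaulay and generated in
degree $1$.
\end{theorem}

\begin{proof}
Theorem \ref{limits} shows that (i) implies (ii), and Theorem
\ref{degeneration} that (ii) implies (iii). Next, (iii) implies (iv) by
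Lemma \ref{glue} (iii), semicontinuity and the constancy of Euler
characteristics. Clearly, (iv) implies (v).

Assume (v). By the proof of Corollary \ref{bound}, the sheaf
$\cA\otimes L$ and its subsheaf $F_*\cO_{Y_0}\otimes L$ have the same
global sections. The former is globally generated by Lemma \ref{glue}
(iv). So both sheaves coincide, and (iii) holds.

Assume (iii). By flatness, $f_*\cO_Y$ and $\cA$ have the same pairing
with every class of $K(X)$. Using Lemma \ref{general} (i), Lemma
\ref{glue} (ii) and (B), we obtain
$$
\chi(\cO_{Y_w})=\chi([f_*\cO_Y]\cdot[\cO_{X^w}])
=\sum_v n_v\,\chi([\cI_v]\cdot[\cO_{X^w}])=n_w.
$$
If $Y_w$ is a curve, then it is smooth with $n_w$ components, so that
all of them are rational. This proves (i).

Under these conditions, $X_\Pi$ is Cohen-Macaulay by (ii). Let $L$ be
ample. Since higher cohomology vanishes in the family $\cY$, the
surjectivity in Lemma \ref{glue} (iv) passes to the general fiber: the
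product map
$$
H^0(Y,L)\otimes H^0(X,L^k)\to H^0(Y,L^{k+1})
$$
is surjective for all $k\geq 0$. By (A), the section ring of $Y$ is
generated in degree $1$, so that $L$ is very ample on $Y$. Finally,
$H^i(Y,L^k)=0$ for $0<i<d$ and all integers $k$. This follows from
Corollary \ref{rational} if $k\geq 0$, and from the Kawamata-Viehweg
theorem on a resolution if $k<0$. So that ring is Cohen-Macaulay.
\end{proof}

\medskip

\noindent
{\sl Example 2.} Let $Y$ be the normalization of a multiplicity-free
subvariety $V$. Then all $n_w$ are $0$ or $1$ by Lemma \ref{divide}, and
$X_\Pi$ is a reduced union of Schubert varieties in $X$. The surjection
$\cO_X\to\cA$ factors through $F_*\cO_{Y_0}$; so $Y_0=X_\Pi$, and $Y$
has sectional genus zero. Moreover, $F$ is a closed immersion on $Y_0$,
and hence on the general fiber. Thus, $V$ is normal, and we recover the
main theorem of \cite{B3} over $\mC$.

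\medskip

\noindent
{\sl Example 3.} Let $\chi_1,\ldots,\chi_n$ be characters of a torus
that span a subgroup of finite index in its character group. They define
a finite morphism from the toric variety $Y$ of the zonotope
$\sum_i[0,\chi_i]$ to $X=(\mP^1)^n$. The non-empty Schubert sections
correspond to the linearly independent subsets $I$ of these characters.
Their components are closures of cosets of subtori, so that $Y$ has
sectional genus zero. The number $n_I$ is the index of the lattice
spanned by $I$ in its saturation; thus, arbitrary multiplicities occur.
For $L=\cO(k_1,\ldots,k_n)$ with all $k_i\geq 0$, Theorem \ref{main}
gives $h^0(Y,L)=\sum_I n_I\prod_{i\in I}k_i$. This is Stanley's formula
for the number of lattice points in a zonotope \cite{St}.

\section{Orbit closures of spherical subgroups}

Let $H$ be a connected spherical subgroup of $G$, that is, a closed
connected subgroup with finitely many orbits in $G/B$. There is no loss
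in assuming connectedness: the components of an orbit closure of any
spherical subgroup are orbit closures of its identity component.

\begin{theorem}\label{spherical}
Let $Y$ be a normal $H$-variety with a finite $H$-equivariant morphism
$f:Y\to X$. Then $Y$ has sectional genus zero.
\end{theorem}

\begin{proof}
In this proof we do not translate $f$. Say that an algebraic set is
{\sl of Tate type} if the mixed Hodge structure on its rational
cohomology with compact supports involves only Hodge types $(r,r)$. If
a closed subset and its complement are of Tate type, then so is the
whole set.

Let $\psi:Z\to G/B$ be an $H$-equivariant morphism from a projective
algebraic set, with all fibers of Tate type. For a simple root $\alpha$
with minimal parabolic subgroup $P_\alpha$, consider the second
projection
$$
Z\times_{G/P_\alpha}G/B\to G/B.
$$
We claim that its fibers are of Tate type as well. Such a fiber is
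$\psi^{-1}(\Lambda)$, where $\Lambda\cong\mP^1$ is a fiber of
$G/B\to G/P_\alpha$. The stabilizer of $\Lambda$ in $H$ has finitely
many orbits in $\Lambda$. So its identity component acts non-trivially,
and the same holds for some subgroup $K$ isomorphic to $\mC$ or
$\mC^*$. Let $Kx$ be the open $K$-orbit in $\Lambda$. Its complement and
the isotropy group $K_x$ are finite, and
$$
\psi^{-1}(Kx)\cong(K\times\psi^{-1}(x))/K_x.
$$
This set is of Tate type, as a finite quotient of a product of such
sets. Its complement in $\psi^{-1}(\Lambda)$ is a finite disjoint union
of fibers of $\psi$. The claim follows.

Start with $Z=Y\times_X G/B$, which is finite over $G/B$, and apply the
claim successively to simple roots $\alpha_1,\ldots,\alpha_k$. The fiber
of the resulting morphism at $gB$ is a projective algebraic set $\Phi$
of Tate type. Its image in $Y$ is
$$
f^{-1}(gP_{\alpha_k}\cdots P_{\alpha_1}P/P).
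$$
Every translate of an opposite Schubert variety has the form
$gP_{\alpha_k}\cdots P_{\alpha_1}P/P$. So every one-dimensional Schubert
section $\Gamma$ of $Y$ is the image of such a set $\Phi$. As $\Gamma$
is a smooth projective curve, $H^1(\Gamma)$ embeds into $H^1(\Phi)$: each
component of $\Gamma$ is dominated by a projective curve in $\Phi$. But
$H^1(\Gamma)$ involves only the types $(1,0)$ and $(0,1)$. Thus, it
vanishes.
\end{proof}

\begin{corollary}\label{orbits}
Let $V$ be an $H$-orbit closure in $X$, with class $\sum c_u[X_u]$ and
normalization $Y$.

\noindent
(i) $Y$ degenerates flatly to the seminormal Cohen-Macaulay scheme
$X_\Pi$, whose irreducible components are $c_u$ copies of each $X_u$.
Every reduced limit of translates of $Y$ is Cohen-Macaulay and Du Bois.

\noindent
(ii) $Y$ has rational singularities. For any globally generated $L$ on
$X$, we have $H^i(Y,L)=0$ for $i\geq 1$, and
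$$
h^0(Y,L)=\sum_w n_w\,h_w(L),
$$
where each non-zero $n_w$ is a power of $2$.
\end{corollary}

\begin{proof}
The action of $H$ lifts to $Y$. So Theorem \ref{spherical}, Theorem
\ref{main} and Corollary \ref{rational} apply. The non-zero $c_u$ are
powers of $2$, by \cite{B1} applied to the preimage of $V$ in $G/B$. By
Lemma \ref{divide}, so are the non-zero $n_w$.
\end{proof}

An $H$-orbit closure in $G/B$ and the corresponding $B$-orbit closure in
$G/H$ have isomorphic preimages in $G$, and these preimages are smooth
over them. So the normalization of any $B$-orbit closure in $G/H$ has
rational singularities as well.

\medskip

\noindent
{\sl Example 4.} Let $X$ be the variety of flags $(x,\lambda)$ in
$\mP^2$, where $x$ is a point of the line $\lambda$. Let
$H={\rm SO}(3)$ preserve a smooth conic, and let $V$ be the set of flags
such that $x$ lies on this conic. Then $V\cong\mP^1\times\mP^1$ is an
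$H$-orbit closure of class $2[X_u]$, where $X_u$ consists of the flags
such that $x$ lies on the $B$-stable line. Let $X_a$ (resp.\ $X_b$) be
the Schubert curve along which only $x$ (resp.\ only $\lambda$) varies.
Then
$$
n_1=1,\quad n_a=2,\quad n_b=1,\quad n_u=2.
$$
So $V$ degenerates to two copies of the ruled surface $X_u$, glued along
the fiber $X_b$. If $L$ is the pull-back of $\cO(1)$ from the dual
plane, then $h_1(L)=h_b(L)=h_u(L)=1$ and $h_a(L)=0$. We obtain
$h^0(V,L)=4$, whereas $h^0(X,L)=3$. The second sheet accounts for the
section that does not extend to $X$.

\end{document}
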